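\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{hyperref}

\makeatletter \@addtoreset{equation}{section} \makeatother

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Prob}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Tr}{\mathrm{Tr}\,}

\begin{document}

\title{Fluctuations of the eigenvalues of large random graphs around the universal cover. Diluted regime.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random graphs whose mean degree is at least a large power of $\log n$. From the eigenvalue distribution of
the centered adjacency matrix we subtract that of its universal cover. We prove that the remainder has the Gaussian
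fluctuations of the Wigner ensemble on all scales in the bulk. For the counting function the remainder is asymptotically
normal with variance $\pi^{-2}\log n$, and its maximum is $(\sqrt2/\pi+o(1))\log n$. As an application we obtain a central
limit theorem for linear statistics in the degenerate case left open by Shcherbina and Tirozzi.
\end{abstract}

\section{Introduction}\label{s:1}

Let $\mathbf{G}(n,p_n/n)$ be the Erd\H{o}s--R\'enyi graph, in which every pair of $n$ vertices is joined independently
with probability $p_n/n\le 1/2$ (see \cite{JLR}). It is called \textit{sparse} if $p_n$ is bounded and \textit{diluted} if
$p_n\to\infty$. We denote its adjacency matrix by $\widetilde\A=\{\widetilde a_{ij}\}$ and work with the centered and
normalized matrix $\A$ with entries
\begin{equation}\label{ER}
a_{ij}=\frac{\widetilde a_{ij}-p_n/n}{\sqrt{p_n(1-p_n/n)}}\quad(i\ne j),\qquad a_{ii}=0.
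\end{equation}
For most of the paper we need only that $\A$ is real symmetric with zero diagonal, that the entries $a_{ij}$, $i<j$, are
i.i.d., and that
\begin{equation}\label{A}
\E\{a_{ij}\}=0,\qquad \E\{a_{ij}^2\}=1/n,\qquad |a_{ij}|\le h\le(\log n)^{-C_0}.
\end{equation}
Here $C_0$ is a sufficiently large absolute constant. The matrix (\ref{ER}) satisfies (\ref{A}) with $h=p_n^{-1/2}$ if
$p_n\ge(\log n)^{2C_0}$. For a test function $\varphi$ we set
\[
\N_n[\varphi]=\Tr\varphi(\A),\qquad \varphi_k=\frac2\pi\int_0^\pi\varphi(2\cos\theta)\cos k\theta\,d\theta .
\]

The limit of $n^{-1}\N_n[\varphi]$ is given by the semicircle law for diluted graphs \cite{KKPS}, and by a law depending
on the mean degree for sparse ones \cite{KSV}. In the sparse case $\N_n[\varphi]$ has Gaussian fluctuations of order
$n^{1/2}$ \cite{ST:10,BGM}. For a Wigner matrix the fluctuations are of order one \cite{LP,S}, and the limiting variance is
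\begin{equation}\label{VW}
\frac12\sum_{k\ge1}k\varphi_k^2+\frac{\kappa_4}{2}\varphi_2^2+\frac{w_2-2}{4}\varphi_1^2 ,
\end{equation}
where $\kappa_4$ and $w_2$ are the normalized fourth cumulant of the off-diagonal entries and the normalized variance of
the diagonal ones. For diluted graphs $\kappa_4\sim n/p_n$. Accordingly, Shcherbina and Tirozzi \cite{ST:12} proved that,
when $p_n=o(n)$, the fluctuations of $\N_n[\varphi]$ are Gaussian with variance $\varphi_2^2\,n/2p_n$ to leading order.
They asked what happens if $\varphi_2=0$, and suggested that the answer may depend on the growth of $p_n$.

The first sum in (\ref{VW}) is the universal one. It describes a logarithmically correlated Gaussian field, which governs
the spectrum of a Wigner matrix down to the level spacing. In particular, the number of eigenvalues below a bulk energy is
asymptotically normal with variance of order $\log n$ \cite{Gu,OR,BM,LS}, and its largest deviation is an explicit
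multiple of $\log n$ \cite{CFLW,BLZ}.

For diluted graphs this field is hidden under much larger fluctuations. For $n^\varepsilon\le p_n\le n^{1-\varepsilon}$,
He \cite{He} showed that the counting function at a nonzero bulk energy fluctuates on the scale $(n/p_n)^{1/2}$, and he
also treated the trace of the resolvent on mesoscopic scales. For $p_n\ge n^\varepsilon$, random corrections to the
semicircle law were introduced in \cite{HLY,Lee,HY}. Huang and Yau \cite{HY} proved that the eigenvalues are rigid around
the corrected law up to factors $n^{o(1)}$. For polylogarithmic $p_n$, local laws are proved in \cite{HKM,HK}, and bulk
universality is proved in \cite{HK} by means of \cite{BH}. As far as we know, the fluctuations which remain after the random
correction have not been identified, even for $p_n=n^\alpha$ with $0<\alpha<1$.

In this paper we identify them, using a correction which is exact to all orders in $1/p_n$. Regard $\A$ as a system of
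weights on the edges of the complete graph. Let $\mathbb T$ be the universal cover of this graph, that is, the tree of
non-backtracking paths starting from one vertex. Let $\A_{\mathbb T}$ be the operator on $\ell^2(\mathbb T)$ with the
lifted weights, and let $\tilde\imath$ be any vertex of $\mathbb T$ over $i$. Set
\begin{equation}\label{T}
\T_n[\varphi]=\sum_{i=1}^n\varphi(\A_{\mathbb T})_{\tilde\imath\tilde\imath},\qquad
\D_n[\varphi]=\N_n[\varphi]-\T_n[\varphi].
\end{equation}
For $\varphi(\lambda)=\lambda^k$ the number $\T_n[\varphi]$ is the part of $\Tr\A^k$ coming from the closed walks which can
be contracted by erasing back-and-forth steps. The functional $\T_n$ is a random symmetric measure of mass $n$, and it
depends only on the squares $a_{ij}^2$. We write $\N_n(E)$, $\T_n(E)$, $\D_n(E)$ when $\varphi$ is the indicator of
$(-\infty,E]$. Finally, set
\begin{equation}\label{MV}
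M[\varphi]=\frac12\sum_{k\ge3}\varphi_{2k},\qquad V[\varphi]=\frac12\sum_{k\ge3}k\varphi_k^2 .
\end{equation}

\begin{theorem}\label{t:1}
Assume (\ref{A}), and let $\varphi\in C_0^\infty(\mathbb R)$ be real valued.

(i) If $\varphi$ is analytic in neighborhoods of $\pm2$, then $\D_n[\varphi]$ converges in distribution to a Gaussian
random variable with mean $M[\varphi]$ and variance $V[\varphi]$.

(ii) If $|E|<2$, $\eta_n\to0$ and $n\eta_n\to\infty$, then $\D_n[\varphi((\cdot-E)/\eta_n)]$ converges in distribution to
a Gaussian random variable with zero mean and variance
\[
\frac1{2\pi^2}\iint\Big(\frac{\varphi(\lambda_1)-\varphi(\lambda_2)}{\lambda_1-\lambda_2}\Big)^2d\lambda_1d\lambda_2 .
\]
\end{theorem}

Note that $V[\varphi]$ is the value of (\ref{VW}) for $\kappa_4=-2$ and $w_2=0$, which corresponds to a full matrix of
random signs with zero diagonal. So once the cover is subtracted, the limit does not depend on $p_n$ or on the law of the
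entries. The main result extends this to the counting function.

\begin{theorem}\label{t:2}
Assume (\ref{A}), and let $I\subset(-2,2)$ be a compact interval of positive length.

(i) Let $E_1,\dots,E_r\in I$, possibly depending on $n$, satisfy $-\log(|E_j-E_k|+n^{-1})/\log n\to c_{jk}$. Then the vector
$\{\pi\D_n(E_j)/\sqrt{\log n}\}_{j=1}^r$ converges in distribution to a Gaussian vector with zero mean and covariance
$\{c_{jk}\}$.

(ii) In probability,
\[
\frac1{\log n}\sup_{E\in I}|\N_n(E)-\T_n(E)|\to\frac{\sqrt2}{\pi}.
\]
\end{theorem}

Both constants are those of the Gaussian Orthogonal Ensemble. By interlacing, the theorem also applies to $\widetilde\A$,
after the obvious change of the energy variable. Near zero the centering becomes deterministic.

\begin{corollary}\label{c:1}
Let $(\log n)^{2C_0}\le p_n\le n/2$, and let $n_-$ be the number of nonpositive eigenvalues of $\widetilde\A$. Then
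\[
\frac{\pi(n_--n/2)-\sqrt{p_n/(1-p_n/n)}}{\sqrt{\log n}}
\]
converges in distribution to a standard Gaussian random variable.
\end{corollary}

We now return to the question of \cite{ST:12}.

\begin{theorem}\label{t:3}
Consider the matrix (\ref{ER}) with $(\log n)^{2C_0}\le p_n=o(n)$. Let $\varphi$ be as in Theorem \ref{t:1}(i), with
$\varphi_2=0$ and $V[\varphi]>0$. Assume that $\varphi_4\ne0$, or that $\varphi$ is odd, or that
$p_n\ge n^{1/3+\varepsilon}$ for some $\varepsilon>0$. Then $(\N_n[\varphi]-\E\{\N_n[\varphi]\})/\sigma_n$ converges in
distribution to a standard Gaussian random variable, where
\[
\sigma_n^2=2\varphi_4^2\,\frac{n}{p_n^2}+V[\varphi].
\]
The same holds if $\A$ is multiplied by $(1-p_n/n)^{1/2}$, as in \cite{ST:12}.
\end{theorem}

The answer therefore does depend on the growth of $p_n$, with a transition at $p_n\asymp n^{1/2}$. In the cases with
$\varphi_2=\varphi_4=0$ not covered by Theorem \ref{t:3}, Theorem \ref{t:1} reduces the problem to the functional $\T_n$,
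which we do not expand further. We also do not treat $p_n<(\log n)^{2C_0}$, nor test functions which are only smooth at
the edges.

The proof has two main ingredients. The diagonal of the resolvent of $\A_{\mathbb T}$ solves the algebraic system of
Aomoto \cite{Ao} (see also \cite{GK}). When the resolvent of $\A$ is substituted into this system, \emph{every} term of the
error contains an off-diagonal resolvent entry. We then estimate all terms of order three and higher at once, as Schur
multipliers acting on this entry. This replaces an expansion whose length would have to grow like $\log n/\log p_n$.

Several other ideas are borrowed. Comparison with the resolvent of a tree is standard for regular graphs and lifts
\cite{BHY,HX}. The differential equation for the characteristic function is as in \cite{LP,ST:12}. Sub-Gaussian bounds
were derived from loop equations in \cite{BMP}. The lower bound for the maximum uses the multiscale second moment method
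of \cite{Ki}.

\section{Proofs}

We write $\ell=\log n$, $z=E+i\eta$ and $\vartheta=(n|\eta|)^{-1}$. Fix a small $\kappa>0$ and set
\[
D=\{z:\ |E|\le\kappa^{-1},\ |z\pm2|\ge\kappa,\ \kappa/n\le|\eta|\le1-\kappa,\ \ |\eta|\ge\kappa n^{-1/2}\hbox{ if }|E|>2\}.
\]
Since $\kappa$ is arbitrary, the estimates proved on $D$ hold also in discs of radius $c|\eta|$ around its points. By the
Cauchy formula, a bound for an analytic function can therefore be differentiated at the price of a factor $|\eta|^{-1}$.
By conjugation we may assume $\eta>0$ when convenient.

The notation $X\lesssim Y$ means $|X|\le CY$, where $C$ may depend on fixed parameters such as $\kappa$. The notation
$X\prec Y$, or $X=O_\prec(Y)$, means $|X|\le\ell^CY$ for large $n$, with an absolute constant $C$ independent of $C_0$.
These relations are deterministic on the event under discussion. The constant $C_0$ is chosen last, so that every quantity
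$O_\prec(h)$ below tends to zero. Note that $h\ge n^{-1/2}$.

For $v\in\mathbb C^n$ put $\langle v\rangle=n^{-1}\sum v_i$ and $\|v\|=\langle|v|^2\rangle^{1/2}$. For a matrix,
$\|\cdot\|$ and $\|\cdot\|_\infty$ are the operator norms in $\ell^2$ and $\ell^\infty$. Let $J$ be the matrix with all
entries $1/n$, and set
\begin{gather*}
s_{ik}=a_{ik}^2,\qquad S=\{s_{ik}\},\qquad b_i=\sum_ks_{ik}-1,\qquad Q=\sum_ib_i^2,\\
G=(\A-z)^{-1},\qquad g_i=G_{ii},\qquad\gamma_n=\Tr G,\qquad
x_i=\big((\A_{\mathbb T}-z)^{-1}\big)_{\tilde\imath\tilde\imath},\\
\delta=g-x,\qquad\mu=\langle\delta\rangle,\qquad u(z)=n\mu=\D_n[(\cdot-z)^{-1}].
\end{gather*}
Let $f=f(z)$ be the Stieltjes transform of the semicircle law. It satisfies
\[
f^2+zf+1=0,\qquad \frac1{z+2f}=-\frac{f'}{f}=-\frac f{1-f^2}.
\]

\begin{lemma}\label{l:1}
There is an event $\Omega_0$ with $\Prob\{\Omega_0^c\}\le e^{-\ell^{12}}$ on which
\begin{equation}\label{apr1}
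\|\A\|\prec1,\qquad\|S-J\|+\|b\|_\infty\prec h,\qquad\langle b\rangle\prec h^2,
\end{equation}
and, for all $z\in D$ and all $i$,
\begin{equation}\label{apr2}
(|\A-z|^{-1})_{ii}\prec1,\qquad|g_i|^{-1}\prec1,\qquad|g_i-f|\le\ell^{-1}\ \hbox{ if }|\eta|\ge\kappa n^{-1/2}.
\end{equation}
\end{lemma}

\textit{Proof.} The bounds (\ref{apr1}) follow from the scalar and matrix Bernstein inequalities \cite{Tr}, because
$s_{ik}\le h^2$ and $\E\{s_{ik}^2\}\le h^2/n$.

The main theorem of \cite{HKM} states the following, with an absolute constant $C_*$. Let $n^{-1}<\eta\le1$, $r\ge10$, and
$\zeta=(rh^2)^{1/4}+r(n\eta)^{-1/6}+rh/\log(n\eta)$. If $t\zeta\le1$, then
\[
\Prob\{\max_{i,j}|G_{ij}-f\delta_{ij}|>t\zeta\}\le n^5(C_*/t)^r .
\]
Take $r=\ell^{13}$ and $t=eC_*$, and use a net of polynomial size. With the required probability we get
$|g_i-f|\le\ell^{-1}$ for $|E|\le2/\kappa$ and $\ell^{100}/n\le\eta\le1$.

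Hence the spectral measure of $\A$ at $i$ gives mass $\lesssim|I'|+\ell^{100}/n$ to every interval
$I'\subset[-2/\kappa,2/\kappa]$. A dyadic decomposition around $E$ gives the first bound of (\ref{apr2}). The second one
needs proof only for $\eta<\ell^{100}/n$. There $|E|\le2$, and it follows because $\Im g_i/\eta$ decreases in $\eta$.
$\square$

\medskip

Suppose that $\tau$ is added to the entries $(i,k)$ and $(k,i)$ of a symmetric matrix whose resolvent has entries $g_i$,
$g_k$ and $G_{ik}=c$. By the rank two perturbation formula, the characteristic polynomial is multiplied by
$\Delta=(1+\tau c)^2-\tau^2g_ig_k$, and the three entries become
\begin{equation}\label{rank2}
\frac{g_i}{\Delta},\qquad\frac{g_k}{\Delta},\qquad\frac{c+\tau(c^2-g_ig_k)}{\Delta}.
\end{equation}
For $v$ near $0$ and for a vector $y$ put
\begin{gather*}
\psi(v)=\tfrac12(1-\sqrt{1+4v})=-v+O(v^2),\qquad R_i(y)=1+zy_i-\sum_k\psi(s_{ik}y_iy_k),\\
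\varepsilon_{ik}=a_{ik}G_{ik}-\psi(s_{ik}g_ig_k).
\end{gather*}
Since $(\A G)_{ii}=1+zg_i$, we have the exact identity
\begin{equation}\label{res}
R_i(g)=\sum_k\varepsilon_{ik}.
\end{equation}

Let $g_i^0$, $g_k^0$ and $c=c_{ik}$ be the resolvent entries of the matrix in which $a_{ik}=a_{ki}$ is replaced by zero.
Apply (\ref{rank2}) to this matrix with $\tau=t=a_{ik}$. We see that $\varepsilon_{ik}$ is an analytic function of the two
small variables $tc$ and $t^2g_i^0g_k^0$. It vanishes for $c=0$, and it equals $tc/(1+tc)$ for $g_i^0g_k^0=0$. Thus
\begin{equation}\label{eps}
\varepsilon_{ik}=tc\,\big(1-tc+t^2c^2\alpha_1+t^2g_i^0g_k^0\alpha_2\big),
\end{equation}
where $\alpha_1,\alpha_2$ are universal analytic functions of these two variables near the origin.

On a tree, removing an edge separates its ends, so $c=0$. Hence $R(x)=0$ for large $|z|$. This is Aomoto's system. We
will also write it by means of
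\begin{equation}\label{rho}
R_i(y)=1+y_i\big(z+(Sy)_i-\rho_i(y)\big).
\end{equation}
On $\Omega_0$ we have $\sum_ks_{ik}^2\lesssim h^2$. So on a polydisc $\|y\|_\infty\prec1$ the map $\rho$ is
$O_\prec(h^2)$, and its Lipschitz constant is $O_\prec(h^2)$ in both of our norms.

\begin{lemma}\label{l:2}
Assume (\ref{apr1}). Then $x$ continues analytically from the upper half-plane to
$U=\{z:\eta>-c_0/\ell,\ |z\pm2|>\kappa/2\}$, where $c_0=c_0(\kappa)>0$. On $U$ it is the only solution of $R(x)=0$ with
$\|x-f\|_\infty\le\ell^{-2}$, and
\begin{equation}\label{x}
\|x-f\|_\infty\prec h,\qquad\|x-f-f^3b\|\prec h^2 .
\end{equation}
For $z\in D$ let $R'$ be the Jacobi matrix of $R$ at $x$, and let $l_i=-(z+2f)x_i'/x_i$. Then
\begin{gather}
\|(R')^{-1}\|_\infty\lesssim\ell,\qquad\|l-1\|_\infty\prec h,\qquad\sum_il_iR'_{ik}=z+2f,\label{l}\\
\frac{\partial}{\partial s_{ik}}\sum_jx_j=-\psi'(s_{ik}x_ix_k)\,(x_ix_k)' .\label{ds}
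\end{gather}
\end{lemma}

\textit{Proof.} The function $f$ continues to $U$ with $|f|\le1+1/\ell$ and $|1-f^2|\gtrsim1$. Since $\|S-J\|=o(1)$, we
have $\|(1-f^2S)^{-1}\|\lesssim1$.

Let $m=\lceil\ell\rceil$. For $j\le m$ we have $\|S^j\|_\infty\le(1+\|b\|_\infty)^j\lesssim1$. The identity
\[
S^m=(S-J)^m+\sum_{j<m}S^jJ(S-J)^{m-1-j}
\]
then gives $\|S^mv\|_\infty\lesssim\|v\|$. Therefore
\begin{equation}\label{stab}
\|(1-f^2S)^{-1}\|_\infty=\Big\|\sum_{j<m}(f^2S)^j+(f^2S)^m(1-f^2S)^{-1}\Big\|_\infty\lesssim\ell .
\end{equation}

Put $\omega=fb+Sy-\rho(f+y)$. By (\ref{rho}), the equation $R(f+y)=0$ takes the form
\[
(1-f^2S)y=f^3b-f^2\rho(f+y)+\frac{f^3\omega^2}{1-f\omega},
\]
where the last term is computed entrywise. By (\ref{stab}) this is a contraction on the ball $\|y\|_\infty\le\ell^{-2}$.
Its solution is analytic in $z$ and is $O_\prec(h)$. It coincides with $x-f$ for large $|z|$, and hence everywhere.

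Now $(1-f^2S)y=f^3b+O_\prec(h^2)$, and $\|Sb\|\le|\langle b\rangle|+\|S-J\|\,\|b\|\prec h^2$. This gives the second bound
of (\ref{x}). By the Cauchy formula in $U$, the bounds (\ref{x}) can be differentiated at points of $D$, so
$\|l-1\|_\infty\prec h$. Also $R'=-f^{-1}(1-f^2S)+O_\prec(h)$ in the norm $\|\cdot\|_\infty$, which gives the first bound
of (\ref{l}).

Finally, $R'_{ik}x_k=R'_{ki}x_i$, and differentiation of $R(x)=0$ in $z$ gives $R'x'=-x$. These two facts imply
$\sum_i(-x_i'/x_i)R'_{ik}=1$, which is the last relation of (\ref{l}). Differentiating $R(x)=0$ in $s_{ik}$ and pairing
with $-x'/x$, we get (\ref{ds}). $\square$

\begin{lemma}\label{l:3}
There is an event $\Omega_1\subset\Omega_0$ with $\Prob\{\Omega_1^c\}\le e^{-\ell^{10}}$ on which, for all $z\in D$,
\begin{gather}
\|\delta\|^2\prec\vartheta,\qquad|z+2f+\mu|\gtrsim1+|\mu|,\label{delta}\\
(z+2f+\mu)\mu=\frac1n\sum_{i<k}(l_i+l_k)\varepsilon_{ik}+O_\prec(h\vartheta).\label{sc}
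\end{gather}
\end{lemma}

\textit{Proof.} Fix $z$ and set $N=\|R(g)\|$. We show first that $N^2\prec\vartheta$ with the required probability.

Let $G^{(i)}$ be the resolvent of $\A$ with the $i$th row and column removed. Set
\[
O_{ik}=\sum_{j\ne i,k}G^{(i)}_{kj}a_{ji},\qquad O_i=\sum_ka_{ik}O_{ik},\qquad
\tau=-a_{ik}G_{ik},\qquad v=a_{ik}g_iO_{ik}.
\]
The Schur complement formulas give $\tau=s_{ik}g_iG^{(i)}_{kk}+v$ and $s_{ik}g_ig_k=\tau+\tau^2-v$. On $\Omega_0$ it
follows that $\tau,v\prec|a_{ik}|$. Since $\psi(\tau+\tau^2)=-\tau$,
\[
\varepsilon_{ik}=\psi(\tau+\tau^2)-\psi(\tau+\tau^2-v)=-v\,(1+O_\prec(|a_{ik}|)).
\]
Thus (\ref{res}) yields $|R_i(g)|^2\prec|O_i|^2+\sum_ks_{ik}|O_{ik}|^2$ on $\Omega_0$. The average of the right side over
the $i$th row is at most
\begin{equation}\label{row}
3n^{-2}\Tr G^{(i)}G^{(i)*}=3\vartheta\,n^{-1}\Im\Tr G^{(i)} .
\end{equation}

Let $\widehat\A$ be obtained by resampling the $i$th row and column, and mark its quantities with a hat. If
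$\widehat\A\in\Omega_0$, then (\ref{row}) is $O_\prec(\vartheta)$, because $|\Tr G^{(i)}-\widehat\gamma_n|\le1/\eta$.

Suppose both matrices are in $\Omega_0$. For $j\ne i$ we have
$g_j-\widehat g_j=G_{ij}^2/g_i-\widehat G_{ij}^2/\widehat g_i$. By (\ref{apr2}) and the identity
$\sum_j|G_{ij}|^2=\Im g_i/\eta$, this gives $\|g-\widehat g\|\prec\vartheta^{1/2}$. The change of the coefficients of $R$
contributes $O_\prec(n^{-1/2})$ to the norm. Hence $|N-\widehat N|\prec\vartheta^{1/2}$.

Let $k_0=\lceil\ell^{10}\rceil$, and let $\Lambda=\ell^C\vartheta^{1/2}$ with $C$ so large that
$|N-\widehat N|\le\Lambda/k_0$. Put $m_k=\E\{1_{\Omega_0}(N+\Lambda)^{2k}\}$. For $k\le k_0$ we have
$(N+\Lambda)^{2k-2}\le e^2(\widehat N+\Lambda)^{2k-2}$. Condition on $\widehat\A$, use (\ref{row}), and average over $i$.
After increasing $C$ we obtain
\[
m_k\le2\Lambda^2m_{k-1}+2\E\{1_{\Omega_0}N^2(N+\Lambda)^{2k-2}\}\le3\Lambda^2m_{k-1}+n^k\,\Prob\{\Omega_0^c\}.
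\]
Thus $m_{k_0}\le(4\Lambda^2)^{k_0}$. The Markov inequality and a net in $z$ give an event $\Omega_1$ on which
$N^2\prec\vartheta$ throughout $D$.

The rest is deterministic. Comparing (\ref{rho}) for $g$ and for $x$, we find
\[
\delta_i=g_ix_i\big((S\delta)_i-\rho_i(g)+\rho_i(x)\big)-x_iR_i(g).
\]
Hence $\|\delta\|\prec|\mu|+N$. Expand $R(g)$ around $x$ and use (\ref{l}) and $\|S-J\|\prec h$:
\begin{equation}\label{pair}
\langle lR(g)\rangle=(z+2f)\mu+\langle l\,\delta\,(S\delta)\rangle+O_\prec(h^2\|\delta\|^2)
=(z+2f+\mu)\mu+O_\prec(h\|\delta\|^2).
\end{equation}

If $|E|\le2$, then $\Im(z+2f+\mu)=\Im(z+f+\langle g\rangle)+o(1)\gtrsim1$. If $|E|>2$, then $\mu=o(1)$ by (\ref{apr2}) and
(\ref{x}), while $|z+2f|\gtrsim1$. This proves the second bound of (\ref{delta}). Since $\mu,N\prec1$, relation
(\ref{pair}) now gives $\mu\prec N$. The first bound of (\ref{delta}) follows, and then (\ref{pair}) and (\ref{res}) give
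(\ref{sc}). $\square$

\medskip

To integrate by parts in (\ref{sc}) we need a suitable norm. For $m=2,3$ let $\mathcal V_m$ be the algebra of arrays with
$m$ indices in $\{1,\dots,n\}$, with the entrywise product and the norm
\[
\|K\|_*=\inf\Big\{\sum_\alpha\prod_{j=1}^m\|v^{(j)}_\alpha\|_\infty:\
K=\sum_\alpha v^{(1)}_\alpha\otimes\dots\otimes v^{(m)}_\alpha\Big\}.
\]
This is a Banach algebra, and $\|K\|_*$ dominates every entry of $K$. The following facts are immediate from the
definition. A matrix $B$ acting on one of the indices has norm at most $\|B\|_\infty$. Identification of two indices is a
contraction from $\mathcal V_3$ to $\mathcal V_2$. The Kronecker symbol has norm one, being an average of products of
characters. Finally,
\begin{equation}\label{dual}
\Big|\sum_{i,k}K_{ik}B_{ik}\Big|\le n\|B\|\,\|K\|_* .
\end{equation}

We also use the Grothendieck inequality (see \cite{Pi}): if $K_{ik}=(\xi_i,\xi'_k)$ for vectors of a Hilbert space, then
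$\|K\|_*\lesssim\max|\xi_i|\max|\xi'_k|$. Apply it to the polar decomposition of $G$, and to the rows of the entrywise
powers of $\A$. On $\Omega_0$ we get
\begin{equation}\label{gro}
\|G\|_*\prec1,\qquad\|\{a_{ik}^j\}\|_*\lesssim h^{j-1}\quad(j\ge1).
\end{equation}

Let $B$ be a function of $\A$, which may depend also on a pair $(i,k)$. We call it \textit{regular of size $W$} at $\A$ if
there is an analytic function $K(\tau)=\sum K_r\tau^r$ with values in $\mathcal V_2$, defined in a disc
$|\tau|\le\ell^{-C}$, with the following two properties. First, $\|K(\tau)\|_*\prec W$. Second, for $i\ne k$ and real
$|\tau|\le2h$, the entry $K_{ik}(\tau)$ is the value of $B$ after $\tau$ is added to $a_{ik}$ and $a_{ki}$.

In this case we set $B[t]=\sum_rK_r\cdot\{(t-a_{ik})^r\}$. This is the array of values of $B$ after $a_{ik}$ is
\emph{replaced} by $t$. By (\ref{gro}),
\[
\|\{(t-a_{ik})^r\}\|_*\lesssim|t|^r+r(|t|+h)^{r-1}.
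\]
So $B[t]$ is again analytic in a disc $|t|\le\ell^{-C}$, with $\|B[t]\|_*\prec W$. We write $B^0=B[0]$, which agrees with
the notation $g_i^0$, and $\dot B=\partial_tB[0]$.

\begin{lemma}\label{l:4}
On $\Omega_0$, for $z\in D$, the quantities $g_i$, $g_k$, $G_{ik}$, $x_i$, $x_k$ and $L_{ik}=l_i+l_k$ are regular of size
$1$. The increment of $Q$ is regular of size $1$, and that of $u(z)$ is regular of size $|\eta|^{-1}$. For $i\ne k$ the
functions $L[t]$ and $Q[t]$ are even in $t$, and $\dot u=-2\partial_zc_{ik}$. Moreover $\|L^0-2\|_*\prec h$, and for every
$K\in\mathcal V_2$
\begin{equation}\label{c}
n^{-2}\sum_{i\ne k}c_{ik}K_{ik}\prec\vartheta\|K\|_*,\qquad n^{-2}\sum_{i\ne k}|c_{ik}|^2\prec\vartheta .
\end{equation}
\end{lemma}

\textit{Proof.} For $g_i$, $g_k$ and $G_{ik}$, regularity follows from (\ref{rank2}) and (\ref{gro}). The increment of
$\gamma_n$ is $-\partial_z\log\Delta$. It is therefore regular of size $|\eta|^{-1}$, and
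$\dot\gamma_n=-2\partial_zc_{ik}$.

Now add $\sigma$ to $s_{ik}$ and $s_{ki}$. We regard the resulting increment $y_j$ of $x_j$ as an array with indices
$(j,i,k)$. It has to solve
\begin{align*}
(R'y)_j={}&(\delta_{ji}+\delta_{jk})\Big[\psi\big((s_{ik}+\sigma)(x_i+y_i)(x_k+y_k)\big)
-\psi\big(s_{ik}(x_i+y_i)(x_k+y_k)\big)\Big]\\
&-\big[R(x+y)-R(x)-R'y\big]_j ,
\end{align*}
where $\delta_{ji}$ is the Kronecker symbol. The right side is a convergent power series built from products,
identifications of indices, multiplication by $\{s_{ik}\}$, and the matrices $\{s_{jm}^r\}$ acting on the first index.
These matrices have norms $\|\cdot\|_\infty\lesssim h^{2r-2}$. So in $\mathcal V_3$ the first line has norm and Lipschitz
constant $O(|\sigma|)$, and the second line is of order $\|y\|_*^2$.

By (\ref{l}) and the contraction principle, for $|\sigma|\le\ell^{-4}$ there is a solution with
$\|y\|_*\lesssim\ell|\sigma|$, analytic in $\sigma$. For real $\sigma=O(h^2)$ it is the true increment, by the uniqueness
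in Lemma \ref{l:2} applied to the perturbed matrix. The construction works for $z$ within distance $O(1/\ell)$ of $D$ in
$U$, so it can be differentiated in $z$. Hence $x_i$, $x_k$, $L_{ik}$ and, by (\ref{ds}), the increment of $\sum_jx_j$ are
analytic $\mathcal V_2$-valued functions of $\sigma$ of norm $O_\prec(1)$. The same is true of the increment
$2\sigma(b_i+b_k)+2\sigma^2$ of $Q$.

Substituting $\sigma=2a_{ik}\tau+\tau^2=t^2-a_{ik}^2$ gives regularity and evenness. Since $\|\{s_{ik}\}\|_*\lesssim h$, it
also gives $\|L^0-L\|_*\prec h$. By (\ref{l}) we conclude that $\|L^0-2\|_*\prec h$.

Finally, taking $t=0$ in $G_{ik}[t]$ shows that $c_{ik}=G_{ik}+a_{ik}K'_{ik}$ with $\|K'\|_*\prec1$. The first bound of
(\ref{c}) follows from (\ref{dual}), since $\|G\|\le|\eta|^{-1}$, $\|\A\|\prec1$, and the diagonal contributes
$O_\prec(n^{-1}\|K\|_*)$. The second follows from $\Tr GG^*=\Im\gamma_n/\eta$. $\square$

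\medskip

For a complex measure $\nu$ on $D$ put $\|\nu\|=\int|\Im z|^{-1}|\nu|(dz)$. Write $\E_\Omega\{\cdot\}=\E\{1_\Omega\,\cdot\}$,
and set
\[
\Gamma(z,w)=\frac{\gamma_n(z)-\gamma_n(w)}{n(z-w)}-f(z)f(w)-f^2(z)f^2(w).
\]
The following approximate loop equation is the key step of the paper.

\begin{proposition}\label{p:1}
Let $z$ and the supports of $\nu_1,\nu_2$ lie in $D\cap\{|\eta|\ge\eta_0\}$, and let $\|\nu_j\|\le\ell^2$. Put
$\xi_j=\int u\,d\nu_j$ and
\[
F=\Phi(\xi_1,\xi_2)e^{i\theta'Q},\qquad F_j=(\partial_j\Phi)(\xi_1,\xi_2)e^{i\theta'Q},
\]
where $\theta'\in[-\ell,\ell]$. Suppose that, on an event $\Omega\subset\Omega_1$, the function $\Phi$ is analytic and
bounded by $W=W(\A)$ in the polydisc of radius $\ell^{-9}$ around $(\xi_1,\xi_2)$. Then
\begin{align}
\E_\Omega\{(z+2f+\mu)u(z)F\}={}&-\E_\Omega\{\Gamma(z,z)F\}
-2\sum_{j=1}^2\E_\Omega\Big\{F_j\int\partial_w\Gamma(z,w)\nu_j(dw)\Big\}\notag\\
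&+O_\prec\Big(\frac h{|\eta|}+\frac1{\sqrt{n\eta_0}}\Big)\E_\Omega\{W\}
+O\Big(n^C\,\Prob\{\Omega^c\}\sup_\Omega W\Big).\label{loop}
\end{align}
\end{proposition}

\textit{Proof.} By Lemma \ref{l:4}, the increments of $\xi_j$ and $Q$ have norm $O_\prec(|\tau|)$. So $F$ and $F_j$ are
regular of size $W$, and
\begin{equation}\label{Fdot}
\dot F=-2\sum_jF_j^0\int\partial_wc_{ik}(w)\,\nu_j(dw).
\end{equation}

Let $\E_t$ denote the average over an independent copy $t$ of $a_{12}$. Replacing $a_{ik}$ by $t$ does not change the law
of $\A$. Hence every regular $B$ satisfies
\begin{equation}\label{resample}
\E_\Omega\{B\}=\E_\Omega\{\E_tB[t]\}
\end{equation}
for each pair $i\ne k$, up to the contribution of the cases in which exactly one of the two matrices lies in $\Omega$.
These contributions make up the last term of (\ref{loop}), and we omit them below.

Apply (\ref{resample}) to $B=L_{ik}\varepsilon_{ik}F$. By (\ref{eps}) and the evenness of $L[t]$,
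\[
B[t]=c\,\big(tL^0F^0+t^2L^0(\dot F-cF^0)+t^3K(t)\big),\qquad\|K(t)\|_*\prec W .
\]
We have $\E_tt=0$, $\E_tt^2=1/n$ and $\E_t|t|^3\le h/n$. By the first bound of (\ref{c}), both the cubic term and the
replacement of $L^0$ by $2$ change $\sum_{i<k}\E_tB[t]$ by $O_\prec(hn\vartheta W)$. So (\ref{sc}) gives
\begin{equation}\label{loop1}
\E_\Omega\{(z+2f+\mu)uF\}=\frac1n\sum_{i\ne k}\E_\Omega\{c_{ik}\dot F-c_{ik}^2F^0\}
+O_\prec(h/|\eta|)\E_\Omega\{W\}.
\end{equation}

It remains to return from $c_{ik}$ to $G_{ik}$. Apply (\ref{resample}) to $B=G_{ik}(z)G_{ik}(w)F$. By (\ref{rank2}),
\[
G_{ik}[t]=c-t(g_i^0g_k^0+c^2)+t^2O_\prec(|c|)+O_\prec(|t|^3).
\]
Therefore the coefficient of $t^2$ in $B[t]$ is
\[
g_i^0(z)g_k^0(z)g_i^0(w)g_k^0(w)F^0+O_\prec\big((|c_{ik}(z)|+|c_{ik}(w)|)W\big).
\]
Here $g_i^0=g_i+O_\prec(h)$ and $F^0=F+O_\prec(hW)$. By (\ref{x}) and (\ref{delta}) we also have
$\|g-f\|\prec h+\vartheta^{1/2}$. Together with the second bound of (\ref{c}), this shows that the average of the
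coefficient over $i\ne k$ equals $f^2(z)f^2(w)F$, up to an error $O_\prec(h+(n\eta_0)^{-1/2})W$.

With the same relative precision,
\[
\frac1n\sum_{i\ne k}G_{ik}(z)G_{ik}(w)=\frac1n\Tr G(z)G(w)-f(z)f(w).
\]
The terms of order $t^3$ in $B[t]$ contribute $O_\prec(hW)$ after summation. By the resolvent identity we arrive at
\begin{equation}\label{cc}
\frac1n\sum_{i\ne k}\E_\Omega\{c_{ik}(z)c_{ik}(w)F^0\}=\E_\Omega\{\Gamma(z,w)F\}
+O_\prec\big(h+(n\eta_0)^{-1/2}\big)\E_\Omega\{W\}.
\end{equation}
Use (\ref{cc}) with $w=z$. Use it also with $F_j$ in place of $F$, differentiated in $w$ and integrated against $\nu_j$.
Then (\ref{Fdot}) and (\ref{loop1}) give (\ref{loop}). $\square$

\medskip

The first consequence is a local law without logarithmic losses.

\begin{lemma}\label{l:5}
For $z\in D$ and integers $1\le k\le2\ell^8$ we have $\E_{\Omega_1}\{|\eta u(z)|^{2k}\}\le(Ck)^k$.
\end{lemma}

\textit{Proof.} Take $\nu_1$ and $\nu_2$ to be point masses of size $|\eta|$ at $z$ and $\bar z$, so that
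$\xi_1=\bar\xi_2=\mu/\vartheta$. Take $\theta'=0$ and
\[
\Phi=\frac{(1+\xi_1\xi_2)^{k-1}\xi_2}{z+2f+\vartheta\xi_1},\qquad T=1+|\xi_1|^2 .
\]
By (\ref{delta}) we may use $W=CT^{k-1/2}$, and
\[
(1+|\mu|)|F|\lesssim T^{k-1/2},\qquad(1+|\mu|)|F_j|\lesssim kT^{k-1}+T^{k-1/2}.
\]
Since $n^{-1}\Tr GG^*\lesssim(1+|\mu|)/|\eta|$, both $|\eta\,\Gamma(z,z)|$ and $|\eta^2\partial_w\Gamma(z,w)|$, for
$w\in\{z,\bar z\}$, are $O(1+|\mu|)$.

Multiply (\ref{loop}), with $\eta_0=|\eta|$, by $|\eta|$. The left side becomes $\E_{\Omega_1}\{T^k-T^{k-1}\}$. The first
error is $O_\prec(h)\E_{\Omega_1}\{W\}$, and the second is $o(1)$ because $W\le n^{3k}$. Thus
\[
\E_{\Omega_1}\{T^k\}\lesssim\E_{\Omega_1}\{T^{k-1/2}\}+k\,\E_{\Omega_1}\{T^{k-1}\}+1,
\]
and the H\"older inequality completes the proof. $\square$

\medskip

By Lemma \ref{l:5} and a net, there is an event $\Omega_2\subset\Omega_1$ with $\Prob\{\Omega_2^c\}\le e^{-\ell^8}$ on
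which $|\eta u(z)|\lesssim\ell^4$ for all $z\in D$.

Call $\nu$ \textit{symmetric} if $\nu(\bar B)=\overline{\nu(B)}$ for all Borel sets $B$. In this case the function
$\varphi_\nu(\lambda)=\int(\lambda-z)^{-1}\nu(dz)$ is real, and $\int u\,d\nu=\D_n[\varphi_\nu]$.

\begin{proposition}\label{p:2}
Let $\nu=\nu_n$ be a symmetric measure on $D\cap\{|\eta|\ge\eta_0\}$. Put $X=\int u\,d\nu$, $M=M[\varphi_\nu]$ and
$V=V[\varphi_\nu]$.

(a) There is an absolute constant $C_1$ such that, uniformly over $\|\nu\|\le\ell^2$ and $\eta_0\ge\ell^{C_1}/n$,
\[
\E_{\Omega_2}\{e^X\}=\exp\{M+V/2+o(1)\}.
\]

(b) If $\|\nu\|=O(1)$, $n\eta_0\to\infty$ and $(n\eta_0)^{-1/2}|\nu|(D)\lesssim n^{-1/5}$, then for bounded real $\theta'$
\[
\E\{e^{iX+i\theta'Q}\}=e^{iM-V/2}\,\E\{e^{i\theta'Q}\}+o(1).
\]
\end{proposition}

\textit{Proof.} Use (\ref{loop}) on $\Omega_2$ with $F=e^{\theta X+i\theta'Q}$ and $W=C|F|$. Here $\theta\in[0,1]$ and
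$\theta'=0$ in case (a), while $\theta\in i[0,1]$ in case (b). Divide by $z+2f$ and integrate against $\nu$.

If $\gamma_n/n$ is replaced by $f$, then $\Gamma$ becomes $\Gamma_0(z,w)=\sum_{k\ge3}f^k(z)f^k(w)$. The $k$th Chebyshev
coefficient of $(\lambda-z)^{-1}$ is $\chi_k(z)=2(-1)^k(f^k)'/k$. Consequently
\begin{gather}
-\frac{\Gamma_0(z,z)}{z+2f}=\frac{f^7}{(1-f^2)^2}=\frac12\sum_{k\ge3}\chi_{2k}(z),\label{mean}\\
-\frac{2\partial_w\Gamma_0(z,w)}{z+2f}=\frac12\sum_{k\ge3}k\chi_k(z)\chi_k(w)=\partial_z\partial_w\mathcal C(z,w),
\qquad\mathcal C=2\sum_{k\ge3}\frac{f^k(z)f^k(w)}k .\label{cov}
\end{gather}
So the main terms give $\E_{\Omega_2}\{XF\}\approx(M+\theta V)\E_{\Omega_2}\{F\}$.

To estimate the errors, let $\Theta(z)$ be the supremum of $|\eta u|$ over the disc of radius $c|\eta|$ around $z$. The
term $\mu u$ is at most $\Theta^2(z)/(n\eta_0|\eta|)$. Since $\gamma_n/n-f=\mu+O_\prec(h)$, the Cauchy formula gives
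\[
|\eta|\,|(\Gamma-\Gamma_0)(z,z)|+|\eta\,\Im w|\,|\partial_w(\Gamma-\Gamma_0)(z,w)|
\lesssim\frac{\Theta(z)+\Theta(w)}{n\eta_0}+O_\prec(h).
\]
In case (a) we have $\Theta\lesssim\ell^4$. Also $|X|\lesssim\ell^6$, so the last term of (\ref{loop}) is negligible
compared with $\E_{\Omega_2}\{F\}$. In case (b), $|F|=1$ and $\E_{\Omega_2}\{\Theta^2\}\lesssim1$ by Lemma \ref{l:5} and
the Cauchy formula.

In both cases $Z(\theta)=\E_{\Omega_2}\{F\}$ satisfies
\[
Z'(\theta)=(M+\theta V)Z(\theta)+o(1)\,\E_{\Omega_2}\{|F|\}
\]
uniformly in $\theta$. Integration proves both statements. $\square$

\medskip

\textit{Proof of Theorem \ref{t:1}.} We use the Helffer--Sj\"ostrand formula $\varphi=\varphi_\nu$, where
$\nu=\pi^{-1}\bar\partial\widetilde\varphi\,dE\,d\eta$. Here $\widetilde\varphi$ is a symmetric extension of $\varphi$,
compactly supported in $|\eta|\le1/2$, with $\bar\partial\widetilde\varphi=O(|\eta|^5)$. By (\ref{mean}) and (\ref{cov}),
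removing a part $\nu'$ of $\nu$ supported away from $\pm2$ changes $M$ and $V^{1/2}$ by $O(\|\nu'\|)$.

(i) We can choose $\widetilde\varphi$ analytic near $\pm2$. The part of $\nu$ in $|\eta|\le\eta_0=n^{-1/2}$ contributes
$O(n^{-3/2})$ to $\N_n[\varphi]$ and to $\T_n[\varphi]$. The rest is supported in $D$ if $\kappa$ is small. Proposition
\ref{p:2}(b) applies to any fixed real multiple of it, which proves the claim. Lemma \ref{l:5} shows also that
$\D_n[\varphi]$ is bounded in $L^2$, so that $\E\{\D_n[\varphi]\}\to M[\varphi]$.

(ii) Rescale the extension. The measure $\nu$ then has density $O(|\eta|^5\eta_n^{-6})$ in a box of size $O(\eta_n)$ around
$E$. For bulk energies, $\E\{|u(z)|\}\lesssim|\eta|^{-1}$ holds for all small $\eta\ne0$. For $|\eta|\ge1/n$ this is Lemma
\ref{l:5}. For smaller $\eta$ it follows from the inequality
\[
|m(E+i\eta)-m(E+i/n)|\le(n\eta)^{-1}\Im m(E+i/n),\qquad 0<\eta\le 1/n,
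\]
which holds for the Stieltjes transform $m$ of any positive measure.

Hence the part of $\nu$ in $|\eta|\le\eta_0=(\eta_n/n)^{1/2}$ contributes $o(1)$ in $L^1$. Proposition \ref{p:2}(b) applies
to the rest. Each fixed Chebyshev coefficient of the rescaled function tends to zero, and so does $M$, by (\ref{mean}).
The limit of $V$ follows from the classical identity
\[
\frac12\sum_{k\ge1}k\varphi_k^2=\frac1{2\pi^2}\int_{-2}^2\!\int_{-2}^2
\Big(\frac{\varphi(\lambda_1)-\varphi(\lambda_2)}{\lambda_1-\lambda_2}\Big)^2
\frac{(4-\lambda_1\lambda_2)\,d\lambda_1d\lambda_2}{\sqrt{4-\lambda_1^2}\sqrt{4-\lambda_2^2}}.\qquad\square
\]

\medskip

\textit{Proof of Theorem \ref{t:2}.} Set $\eta_*=\ell^{C_1}/n$ and
\[
U(E,v)=-\int_v^{1/2}\Re u(E+i\eta)\,d\eta .
\]
We first replace $\pi\D_n(E)$ by $U(E,\eta_*)$. For real $\lambda$ and $v>0$ we have
\begin{gather*}
\int_0^{1/2}\Re\frac{d\eta}{\lambda-i\eta}=\frac\pi2\,\mathrm{sign}\,\lambda-\arctan2\lambda,\\
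\int_0^v\Big|\Re\frac1{\lambda-i\eta}-\Re\frac1{\lambda-iv}\Big|d\eta+1_{\{\lambda=0\}}
\lesssim v\,\Im\frac1{\lambda-iv}.
\end{gather*}
The measures $\N_n$ and $\T_n$ have the same mass. So, taking $v=1/n$, we get on $\Omega_0$ for $E\in I$
\begin{equation}\label{red}
|\pi\D_n(E)-U(E,\eta_*)|\lesssim1+\frac{|u(E+i/n)|}n+\int_{1/n}^{\eta_*}|u(E+i\eta)|\,d\eta
+\big|\D_n[\arctan2(\cdot-E)]\big| .
\end{equation}

By \cite{Vu}, $\|\A\|\le2+O(h^{1/2}\ell)$ with probability $1-o(1)$. Orienting $\mathbb T$ away from a root shows that
$\|\A_{\mathbb T}\|\le2(1+\|b\|_\infty)^{1/2}$. So we may cut off the arctangent outside $[-3,3]$. As in the proof of
Theorem \ref{t:1}(i), the last term of (\ref{red}) is then at most $C\int_D|\eta|^5|u|\,dE\,d\eta+o(1)$, uniformly in $E\in I$.

By Lemma \ref{l:5} with $k=1$, the right side of (\ref{red}) is $O(\log\ell)$ in probability for each given $E$. By Lemma
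\ref{l:5} with $k\asymp\ell$ and a net, it is $O(\ell^{1/2}\log\ell)$ for all $E\in I$ simultaneously, with probability
$1-o(1)$. Thus it suffices to prove both statements for $U(E,\eta_*)$.

Proposition \ref{p:2}(a) applies to bounded linear combinations of finitely many $U(E,v)$ with $v\ge\eta_*$. Their joint
Laplace transform on $\Omega_2$ is therefore Gaussian, up to a factor $1+o(1)$. Below, ``mean'' and ``covariance'' refer
to this Gaussian law.

The means are $O(1)$ by (\ref{mean}). In (\ref{cov}) we have $\mathcal C=-2\log(1-f(z)f(w))+O(1)$, and
\[
1-f(z)f(w)=f(z)f(w)\,\frac{z-w}{f(z)-f(w)}.
\]
Over $I$ the modulus of the last expression is of order $|z-w|$ if $z,w$ lie in opposite half-planes, and of order $1$
otherwise. Integrating (\ref{cov}), we find that the covariance of $U(E,v)$ and $U(E',v')$ is
\begin{equation}\label{logcov}
-\log(|E-E'|+v+v')+O(1).
\end{equation}
This proves (i).

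We turn to (ii). Let $I_n$ be a uniform grid in $I$ with mesh of order $1/n$, containing the endpoints. The function
$\N_n(E)$ is monotone, and by (\ref{x}) $\T_n(E)$ changes by $O(1)$ between neighboring grid points. So it suffices to
consider the maximum over $I_n$. The Chernoff bound and a union bound give, for every $\varepsilon>0$,
\[
\max_{E\in I_n}|U(E,\eta_*)|\le(\sqrt2+\varepsilon)\ell
\]
with probability $1-o(1)$.

For the lower bound fix $0<\beta<\sqrt2$ and a large integer $K$. Put $v_j=n^{-j/K}$ and
\[
Y_j(E)=U(E,v_{j+1})-U(E,v_j),\quad1\le j\le K-2,\qquad Y(E)=\sum_jY_j(E).
\]
By (\ref{logcov}), $Y_j(E)$ has variance $\ell/K+O(1)$. The covariance of $Y_i(E)$ and $Y_j(E')$ is $O(1)$ if $i\ne j$ or
$|E-E'|\ge v_j$. Define
\[
P(E)=\frac{1_{\Omega_2}e^{\beta Y(E)}}{\E_{\Omega_2}\{e^{\beta Y(E)}\}}\prod_j
1_{\{|Y_j(E)-\beta\ell/K|\le\ell^{2/3}\}},\qquad\bar P=|I_n|^{-1}\sum_{E\in I_n}P(E).
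\]
Apply the Chernoff bound with exponents $\pm\ell^{-1/3}$ under the measure tilted by $e^{\beta Y(E)}$. It gives
$\E\{P(E)\}\to1$ uniformly in $E$.

To bound $\E\{P(E)P(E')\}$ we distinguish three cases.
\begin{itemize}
\item Let $|E-E'|\ge v_1^{1/2}$. By (\ref{cov}) the covariance of $Y(E)$ and $Y(E')$ is $O(v_1^2/|E-E'|^2)=o(1)$. So the
expectation is at most $1+o(1)$.
\item Let $v_1<|E-E'|<v_1^{1/2}$. The expectation is $O(1)$, and such pairs form a fraction $o(1)$ of all pairs.
\item Otherwise, let $j\in[1,K-2]$ be the largest index with $|E-E'|\le v_j$. Use the indicators in $P(E')$ to bound
$\exp\{\beta\sum_{i\le j}Y_i(E')\}$ by $n^{\beta^2j/K+o(1)}$. The remaining $Y_i(E')$ have bounded covariances with $Y(E)$.
So the expectation is at most $n^{\beta^2j/(2K)+o(1)}$. Such pairs form a fraction $O(n^{-j/K})$, and $\beta^2<2$.
\end{itemize}
Hence $\E\{\bar P^2\}\le1+o(1)$, and $\bar P\to1$ in probability. With probability $1-o(1)$ there is therefore
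$E\in I_n$ with $Y(E)\ge\beta(1-2/K)\ell-o(\ell)$.

The two remaining pieces, $U(E,v_1)$ and $U(E,\eta_*)-U(E,v_{K-1})$, have variances at most $\ell/K+O(1)$. By the union
bound, their maxima over $I_n$ are at most $2\ell/\sqrt K$ with probability $1-o(1)$. Letting $K\to\infty$ and
$\beta\to\sqrt2$ completes the proof. $\square$

\medskip

\textit{Proof of Corollary \ref{c:1}.} Put $E_n=n^{-1}\sqrt{p_n/(1-p_n/n)}$. A positive multiple of $\widetilde\A$ equals
$\A-E_n+nE_nJ$. By interlacing, $n_-=\N_n(E_n)+O(1)$.

By (\ref{x}) and (\ref{apr1}), $\langle x\rangle=f+O_\prec(h^2)$. So near zero the symmetric measure $\T_n$ has density
$n(\pi^{-1}+O(E^2)+O_\prec(h^2))$. Since $nE_n\lesssim h^{-1}$, this gives $\T_n(E_n)=n/2+nE_n/\pi+o(1)$. It remains to
apply Theorem \ref{t:2}(i). $\square$

\medskip

\textit{Proof of Theorem \ref{t:3}.} If $\varphi$ is odd, then $\T_n[\varphi]=0$ and $\varphi_4=0$, so the claim follows
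from Theorem \ref{t:1}(i) and the convergence of the mean.

In general, let $\nu$ be the truncated measure from the proof of Theorem \ref{t:1}(i), so that
$\T_n[\varphi]=\int\sum_jx_j\,d\nu+O(n^{-3/2})$. Put $y=x-f-f^3b$. Note that $\chi_2=(f^2)'$ and $2\chi_4=(f^4)'$. By
(\ref{ds}), on $\Omega_0$,
\[
\frac\partial{\partial s_{ik}}\sum_jx_j=\chi_2+2\chi_4(b_i+b_k)+O_\prec\big(h^2+|y_i|+|y_k|+|y_i'|+|y_k'|\big).
\]
By Lemma \ref{l:4}, this remains true, with the original $b$ and $y$, when $s_{ik}$ varies in $[0,h^2]$. Define
\[
H=\int\sum_jx_j\,d\nu-\varphi_2\sum_{i<k}s_{ik}-\varphi_4Q .
\]
Replacing $a_{ik}$ by $t$ changes $H$ by $O_\prec(|t^2-s_{ik}|(r_i+r_k))$, where
\[
r_i=h^2+\int(|y_i|+|y_i'|)\,d|\nu| .
\]
By (\ref{x}) and the Cauchy formula, $\|r\|\prec h^2$. Outside $\Omega_0$, $H$ is bounded by a power of $n$. Since
$\sum_k(a_{ik}^4+\E_tt^4)\lesssim h^2$ on $\Omega_0$, the Efron--Stein inequality gives
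\begin{equation}\label{H}
\mathbf{Var}\{H\}\prec nh^6=n/p_n^3 .
\end{equation}
This is $o(\sigma_n^2)$ if $\varphi_4\ne0$, and also if $p_n\ge n^{1/3+\varepsilon}$.

Next, let $s^\circ_{ik}=s_{ik}-1/n$ for $i\ne k$. Up to a constant and terms of variance $O(nh^6)$,
\[
Q=2\sum_i\sum_{k<k'}s_{ik}^\circ s_{ik'}^\circ ,
\]
where $k,k'\ne i$. For the matrix (\ref{ER}), $s_{ik}^\circ$ is a constant multiple of $\widetilde a_{ik}-p_n/n$, with
variance $(1+o(1))/(np_n)$. So this sum has variance $(2+o(1))n/p_n^2$. It is a multiple of the centered count of paths with
two edges, which is asymptotically normal when $p_n\to\infty$ \cite[Section 6.4]{JLR}.

Since $\varphi_2=0$, we have $\N_n[\varphi]=\D_n[\varphi]+\varphi_4Q+H+o(1)$. By Proposition \ref{p:2}(b), the variables
$\D_n[\varphi]/\sigma_n$ and $\varphi_4Q/\sigma_n$ are asymptotically independent. Together with (\ref{H}) and the
convergence of $\E\{\D_n[\varphi]\}$, this proves the claim.

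Finally, multiplying $\A$ by $(1-p_n/n)^{1/2}$ replaces $\varphi$ by a family of dilates, for which all the estimates are
uniform. Oddness is preserved, and $\varphi_2$, $\varphi_4$ change by $O(p_n/n)$. The resulting additional terms have
variance $O(p_n/n)=o(1)$. $\square$

\end{document}
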